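\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\E}{\mathbb E}
\newcommand{\bE}{\overline{\mathbb E}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ii}{\mathrm i}
\newcommand{\fr}{\mathfrak r}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fe}{\mathfrak e}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\hX}{\widehat{\mathcal X}}
\DeclareMathOperator*{\av}{av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
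\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Sparse sample covariance matrices down to the critical sparsity]{Edge universality for sparse sample covariance matrices down to the critical sparsity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the largest eigenvalues of sparse sample covariance matrices, down to the logarithmic sparsity at which outliers appear. We prove that, measured from a random spectral edge, they converge to the $\mathrm{Airy}_1$ point process, and we identify the Gaussian fluctuation of that edge. For a bipartite Erd\H{o}s--R\'enyi graph with parts of comparable sizes $M\le N$, the result applies to the nontrivial singular values whenever $Np\ge(B_*+c)\log N$, with an explicit constant $B_*$ that cannot be lowered. The second largest singular value has Tracy--Widom fluctuations for $Np\gg N^{1/3}$ and Gaussian fluctuations for $Np\ll N^{1/3}$. At the transition the limit is an independent sum of the two.
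\end{abstract}
\maketitle

\section{Introduction}

The largest eigenvalue of a sample covariance matrix is a basic statistic for deciding whether high-dimensional data contain a signal. If there is no signal, and the dimension is comparable to the sample size, it has Tracy--Widom fluctuations. This was shown for Gaussian data by Johansson \cite{Johansson} and Johnstone \cite{Johnstone}, for general entries by Pillai and Yin \cite{PY}, and under the optimal tail condition by Ding and Yang \cite{DY}.

Sparse data matrices arise from bipartite random graphs whose edge probability $p$ tends to zero. Hwang, Lee and Schnelli \cite{HLS} proved that the Tracy--Widom law persists for $Np\ge N^{1/3+c}$ after a deterministic shift of the edge. They predicted a transition to Gaussian fluctuations at $Np\sim N^{1/3}$. To our knowledge, theirs has remained the best result on edge fluctuations for this model.

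More is known for sparse symmetric matrices. After the Tracy--Widom results of \cite{EKYY2,LS}, Huang, Landon and Yau \cite{HLY} found the transition and traced it to a random shift of the edge. He and Knowles \cite{HK} extended the Gaussian regime to $Np\ge N^{c}$. In the same range, Lee \cite{Lee} constructed the shift to all orders, and Huang and Yau \cite{HY} proved that subtracting it restores the Tracy--Widom law. These works use expansions in $(Np)^{-1/2}$ of bounded order, and so need polynomially large degrees. Henheik and Knowles \cite{HeKn} recently proved bulk universality for $Np\ge(\log N)^{2+c}$, and left the edge open.

There is an obstruction at $Np\sim\log N$, where vertices of large degree begin to create outliers. See \cite{ADK1,TY} for the symmetric model and \cite{DZ,DWWZ} for the bipartite one. Eigenvector delocalization in this regime is studied in \cite{HKM,ADK2,AW}.

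In this paper we prove edge universality for sparse sample covariance matrices all the way down to this obstruction. The entries may be as large as $(\log N)^{-1/2}$. The only other requirement is that no row or column has a norm close to the value that produces an outlier. In particular, we prove the transition predicted in \cite{HLS}. We do not treat the critical window $Np=(B_*+o(1))\log N$, the lower edge, or rates of convergence.

The proof uses a self-consistent equation for the whole empirical distribution of the diagonal Green function entries. It is a finite-$N$ version of the cavity equation of \cite{AAT}. The error in this equation is too large for edge statistics. However, it is almost constant in the spectral parameter, so it only moves the edge. We estimate its increments by fluctuation averaging (cf.\ \cite{EKYY1}), with no loss of logarithms. This lets us verify the microscopic loop equations, which were used for regular graphs in \cite{HMY}. A theorem of Bourgade and Huang \cite{BH} states that these equations characterize the Airy process. It is the one deep result that we quote.

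Section \ref{sec:model} contains the model and the results. Section \ref{sec:sce} constructs the self-consistent equation and the random edge. Section \ref{sec:local} proves the local laws and locates the largest eigenvalue. Section \ref{sec:TW} identifies the limiting distributions.

\begin{remark}[Notation]
Constants $c,C>0$ do not depend on $N$. We write $f\lesssim g$ for $f\le Cg$, and $f\asymp g$ if also $g\lesssim f$. The symbols $O_P,o_P$ refer to bounds in probability, and $\av$ denotes an average over an index. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $\|f\|_N^2=N^{-1}\sum_y|f_y|^2$. An event is \emph{negligible} if its probability is at most $N^{-D}$, where the constant $D$ may be chosen as large as we wish. Other constants may depend on $D$. The random variables we integrate are bounded by powers of $N$, so negligible events are discarded without comment.
\end{remark}

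\section{The model and main results}\label{sec:model}

\subsection{Motivating example}
Let $B$ be an $M\times N$ matrix of independent Bernoulli variables with parameter $p\le1/2$. It is the biadjacency matrix of the bipartite Erd\H{o}s--R\'enyi graph, the null model for community detection in bipartite networks. Its centered version is
\begin{equation}\label{eq:Bern}
X_{ij}=\frac{B_{ij}-p}{\sqrt{Np(1-p)}} .
\end{equation}
The squared norms of the rows and columns of $X$ are affine functions of the degrees. When $Np\asymp\log N$, the largest degree exceeds the mean degree by a constant factor. Our assumption allows for this.

\subsection{Definitions and notations}
Let $X$ be a real $M\times N$ matrix with i.i.d.\ entries, where $N/M\to d\in(0,\infty)$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $X^\dagger X$. The \emph{excess} of a row or column is its squared Euclidean norm minus the expectation of that squared norm.

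\begin{assumption}\label{ass}
There are constants $C_0,\delta>0$ such that the following hold.
\begin{enumerate}
\item $\E X_{ij}=0$, $\E X_{ij}^2=1/N$, and $|X_{ij}|\le b:=C_0(\log N)^{-1/2}$.
\item With probability tending to one, every row and column has excess at most $d^{-1/2}-\delta$.
\end{enumerate}
\end{assumption}

We define the sparsity parameter by $q^{-2}=N\E X_{ij}^4$, so that $b^{-1}\le q\le\sqrt N$. Set
\[
\lambda_+=(1+d^{-1/2})^2,\qquad \gamma=d^{1/2}(1+\sqrt d)^{-4/3},\qquad
\cX=\frac1M\Tr X^\dagger X-1,\qquad \hX=q\sqrt M\,\cX .
\]
The variable $\hX$ is centered, with variance $1-q^2/N$. If $q\ll\sqrt N$, it is asymptotically standard Gaussian by Lindeberg's theorem. Let $\mathfrak a_1>\mathfrak a_2>\cdots$ be the $\mathrm{Airy}_1$ point process, so that $\mathfrak a_1$ has the GOE Tracy--Widom law.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $X$ satisfy Assumption \ref{ass}. The deterministic number $L_+=\lambda_++o(1)$ and the random variable $\mathcal L$ of Definition \ref{def:L} have the following properties.
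\begin{enumerate}
\item For every fixed $k$, the vector $\gamma N^{2/3}(\lambda_1-\mathcal L,\dots,\lambda_k-\mathcal L)$ converges in distribution to $(\mathfrak a_1,\dots,\mathfrak a_k)$, and it is asymptotically independent of $\hX$.
\item $\mathcal L=L_++\lambda_+\cX+o_P(N^{-2/3}+q^{-1}N^{-1/2})$.
\end{enumerate}
\end{theorem}

In particular, the rescaled gaps $\gamma N^{2/3}(\lambda_j-\lambda_{j+1})$ converge to the Airy gaps in the whole range. For deterministic centering, the theorem immediately gives the following.

\begin{corollary}\label{cor}
Let $X$ satisfy Assumption \ref{ass}, and let $\mathcal N$ be a standard Gaussian variable independent of $\mathfrak a_1$.
\begin{enumerate}
\item If $N^{1/6}/q\to\theta\in[0,\infty)$, then $\gamma N^{2/3}(\lambda_1-L_+)\to\mathfrak a_1+\theta\gamma\lambda_+\sqrt d\,\mathcal N$ in distribution.
\item If $q\ll N^{1/6}$, then $q\sqrt M(\lambda_1-L_+)\to\lambda_+\mathcal N$ in distribution.
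\end{enumerate}
\end{corollary}

The constant $d^{-1/2}$ in Assumption \ref{ass} is optimal, as the next statement shows. The mechanism behind it is known from \cite{ADK1,TY,DWWZ}.

\begin{proposition}\label{prop:out}
Assume only Assumption \ref{ass}(1). For each $\delta>0$ there is $c>0$ such that, with probability tending to one, the number of eigenvalues above $\lambda_++c$ is at least $c$ times the number of rows and columns with excess at least $d^{-1/2}+\delta$.
\end{proposition}

For the graph itself, let $\widehat\lambda_1\ge\widehat\lambda_2\ge\cdots$ be the eigenvalues of $B^\dagger B/(Np(1-p))$. By symmetry we may take $d\ge1$. Set
\[
I(u)=(1+u)\log(1+u)-u,\qquad B_*=1/I(d^{-1/2}).
\]

\begin{theorem}\label{thm:graph}
Fix $c>0$, and let $d\ge1$ and $p\le1/2$.
\begin{enumerate}
\item If $Np\ge(B_*+c)\log N$, then the matrix \eqref{eq:Bern} satisfies Assumption \ref{ass} with $q^2\asymp Np$, and $\widehat\lambda_{j+1}=\lambda_j+o_P(N^{-2/3})$ for each fixed $j$. Hence Theorem \ref{thm:main} and Corollary \ref{cor} hold with $\widehat\lambda_{j+1}$ in place of $\lambda_j$.
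\item If $Np/\log N$ converges to a limit in $(0,B_*)$, then $\widehat\lambda_2\ge\lambda_++c'$ with probability tending to one, for some $c'>0$.
\end{enumerate}
\end{theorem}

\begin{remark}
The hypothesis in \cite{HLS} is $\E|X_{ij}|^k\le(Ck)^{ck}N^{-1}q_0^{2-k}$ for $k\ge3$, with $q_0\ge N^\phi$ and $\phi>1/6$. Our results cover this class as soon as $q_0\ge(\log N)^{c+1}$. Indeed, Markov's inequality with $k=\lceil\log N\rceil$ shows that $|X_{ij}|>(\log N)^{-1/2}$ is a negligible event. Truncating, recentering and rescaling thus changes $X$ by $O(N^{-10})$ in norm. Since $q\gtrsim q_0\gg b^{-1}$, Assumption \ref{ass}(2) follows from \eqref{eq:Freed} below.
\end{remark}

\subsection{Outline of proofs}
We work with the symmetric matrix
\[
H=\begin{pmatrix}0&X^\dagger\\ X&0\end{pmatrix},\qquad G(z)=(H-z)^{-1},\qquad m(z)=\frac1N\Tr G(z),\qquad z=E+\ii\eta .
\]
Its positive eigenvalues are the $\sqrt{\lambda_j}$. Its indices, called vertices, split into the columns $V_1$ and the rows $V_2$ of $X$. We write $n_a=|V_a|$, $\bar a=3-a$, and
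\[
\rho_1=1,\qquad\rho_2=1/d,\qquad\sigma_+=\sqrt{\lambda_+}=\sqrt{\rho_1}+\sqrt{\rho_2}.
\]
A superscript $(T)$ means that a quantity is computed after deleting the vertices in $T$, with all deterministic constants unchanged. We extend $G^{(T)}$ by zero.

For $o\in V_a$, let $h=(H_{ou})_{u\in V_{\bar a}}$ and $\alpha_o=\sum_uh_u^2$. Let $\E_o$ be the expectation over $h$, and $Q_o=1-\E_o$. We use the standard identities
\begin{gather}
G_{oo}=\frac{-1}{t_o+R_o},\qquad t_o:=z+\sum_uh_u^2G^{(o)}_{uu},\qquad R_o:=\sum_{u\ne v}h_uh_vG^{(o)}_{uv},\label{eq:Schur}\\
G_{oy}=-G_{oo}(G^{(o)}h)_y\quad(y\ne o),\qquad G_{xy}-G^{(o)}_{xy}=\frac{G_{xo}G_{oy}}{G_{oo}},\qquad \sum_y|G_{xy}|^2=\frac{\im G_{xx}}\eta,\label{eq:res}\\
N(m-m^{(o)})=(G^2)_{oo}/G_{oo}=G_{oo}\big(1+\langle h,(G^{(o)})^2h\rangle\big).\label{eq:trace}
\end{gather}
The last identity in \eqref{eq:res} is the Ward identity. Together with \eqref{eq:trace}, it gives $|m-m^{(o)}|\le1/(N\eta)$.

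The moments $\mu(z)$ of the diagonal entries of $G(z)$ satisfy an equation $\mu=\cT(z,\mu)+\eps(z)$, with a deterministic map $\cT$. Near the edge this reduces to
\[
z\approx\sigma_N+A_N(m(z)-\zeta_N)^2+\ell_N(\eps(z)),
\]
where $\sigma_N,A_N,\zeta_N$ are numbers and $\ell_N$ is a linear functional. The value of $\eps$ at one mesoscopic point $z_0$ determines the random edge. The increments of $\eps$ on the scale $N^{-2/3}$ produce the loop equations, to which we apply the following theorem.

\begin{theorem}[{\cite[Theorem 1.11]{BH}, orthogonal case}]\label{thm:BH}
Let $S$ be a random Nevanlinna function, extended by $S(\bar w)=\overline{S(w)}$. Suppose that its representing measure is a locally finite sum of unit point masses, with multiplicities allowed, and that each $S(w)$ has finite moments of all orders. Put
\begin{equation}\label{eq:K}
\cK(w,w')=\partial_{w'}\frac{S(w)-S(w')}{w-w'} .
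\end{equation}
Suppose that, for all $n\ge0$ and $w,w_1,\dots,w_n\in\mathbb C\setminus\mathbb R$,
\begin{equation}\label{eq:BH}
\E\Big[\big(S(w)^2+S'(w)-w\big)\prod_jS(w_j)+2\sum_j\cK(w,w_j)\prod_{l\ne j}S(w_l)\Big]=0 .
\end{equation}
Then the poles of $S$ form the $\mathrm{Airy}_1$ point process.
\end{theorem}

We also use four standard inequalities. Rosenthal's inequality states that, for $p\ge2$ and fixed vectors $f_u$ in a Hilbert space,
\begin{equation}\label{eq:Ros}
\E_o\Big\|\sum_uh_uf_u\Big\|^p\lesssim\Big(\av_u\|f_u\|^2\Big)^{p/2}+N\E|X_{11}|^p\,\av_u\|f_u\|^p,\qquad N\E|X_{11}|^p\le b^{p-2}.
\end{equation}
For a real martingale $Y$ started at $0$, with increments bounded by $b_*$ and predictable variation at most $v$, Freedman's inequality \cite{Fr} gives
\begin{equation}\label{eq:Freed}
\PP(|Y|\ge t)\le2\big(\mathrm ev/(b_*t)\big)^{t/b_*}.
\end{equation}
For a sum $Y$ of independent variables with values in $[0,b_*]$, Chernoff's bound gives
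\begin{equation}\label{eq:Cher}
\PP(Y\ge t)\le(\mathrm e\,\E Y/t)^{t/b_*}.
\end{equation}
Finally, let $Y$ be a symmetric $n\times n$ matrix with independent centered entries bounded by $b_*$, and with $\sum_y\E Y_{xy}^2\le v^2$ for all $x$. By \cite[Corollary 3.12 and Remark 3.13]{BvH},
\begin{equation}\label{eq:BvH}
\PP(\|Y\|\ge Cv+t)\le n\,\mathrm e^{-ct^2/b_*^2}.
\end{equation}
In particular, we can fix a large constant $C_1$ such that $\|H\|\le C_1-2$ with probability tending to one.

\section{The self-consistent equation}\label{sec:sce}

Decreasing $\delta$, we assume from now on that Assumption \ref{ass}(2) holds with $5\delta$ in place of $\delta$, and that $5\delta<d^{-1/2}$.

Let $m_1,m_2$ be the Stieltjes transforms that solve $m_a=-1/(z+\rho_{\bar a}m_{\bar a})$. They describe the Marchenko--Pastur law in the variable $z=\sqrt\lambda$. On $[\sigma_+,\infty)$ they are negative and increasing, and $m_a(\sigma_+)=-\rho_a^{-1/2}$. The critical squared norm for a vertex in $V_a$ is
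\[
\alpha_a^*=\rho_{\bar a}+d^{-1/2}=\sigma_+\sqrt{\rho_{\bar a}} ,
\]
which is the value of $\alpha$ at which $\sigma_++\alpha m_{\bar a}(\sigma_+)$ vanishes.

Fix a \emph{base point} $E_0\in[\sigma_+,C_1-1]$ and put $g_a=m_a(E_0)$. The main case is $E_0=\sigma_+$; the other base points serve only to exclude distant outliers. There is a constant $\fr>0$ such that
\[
\re(z+\alpha g_{\bar a})\ge5\fr\qquad\text{if }|z-E_0|\le\fr\text{ and }0\le\alpha\le\alpha_a^*-\delta .
\]
Let $K=\fr^{-1}+\max_a|g_a|$ and $F_k(t)=(-1/t-g_a)^k$, where the type $a$ will be clear from the context. Then $|F_k(t)|\le K^k$ for $|t|\ge\fr$. We work in the Banach space of sequences $\mu=(\mu^a_k)_{a=1,2;\,k\ge1}$ with norm
\[
\|\mu\|=\sum_{a,k}(2K)^{-k}|\mu_k^a|.
\]
For $o\in V_a$ and deterministic numbers $(v_u)_{u\in V_{\bar a}}$, consider
\begin{equation}\label{eq:T}
\E\bigg[\mathbf 1(\alpha_o\le\alpha_a^*-\delta)\sum_{0\le r\le\log N}\frac{F_k^{(r)}(z+\alpha_og_{\bar a})}{r!}\Big(\sum_uh_u^2v_u\Big)^r\bigg].
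\end{equation}
This is a symmetric polynomial in $v$ of degree at most $\log N$. It is therefore a polynomial in the moments $\mu_j^{\bar a}=\av_uv_u^j$ with $j\le\log N$. We denote this polynomial by $\cT_k^a(z,\mu)$.

\begin{lemma}\label{lem:T}
There is $\vartheta>0$ such that $|\cT^a_k|\le2K^k$ on $\{|z-E_0|<\fr,\ \|\mu\|<\vartheta\}$ for large $N$. On this set the holomorphic map $\cT$ converges uniformly, as $N\to\infty$, to the map with components $F_k(z+\rho_{\bar a}(g_{\bar a}+\mu_1^{\bar a}))$.
\end{lemma}

\begin{proof}
Let $n=n_{\bar a}$. By exchangeability, the $r$-th power in \eqref{eq:T} may be replaced by $\mathcal M_r=\sum_\pi h_\pi[\mu]_\pi$. Here $\pi$ runs over the partitions of $\{1,\dots,r\}$. If its blocks have sizes $r_1,\dots,r_j$, then $h_\pi$ is the sum of $\prod_ih_{u_i}^{2r_i}$ over distinct $u_1,\dots,u_j$, and $[\mu]_\pi$ is the average of $\prod_iv_{u_i}^{r_i}$ over distinct $u_1,\dots,u_j$.

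Clearly $h_\pi\le\alpha_o^jb^{2(r-j)}$. We express $[\mu]_\pi$ through the moments by M\"obius inversion and use $|\mu_k^{\bar a}|\le\vartheta(2K)^k$. This gives
\[
|[\mu]_\pi|\le(2K)^r\prod_{i=0}^{j-1}\frac{n\vartheta+i}{n-i}\le(2K)^r(2\vartheta)^j .
\]
The exponential generating function of set partitions now yields, for $t>0$,
\[
|\mathcal M_r|\le(2K)^r\,r!\,t^{-r}\exp\big(2\vartheta\alpha_o(\mathrm e^{tb^2}-1)/b^2\big).
\]
For $r\ge1$ take $t=2Kr/\fr$. Since $rb^2\le C_0^2$, we get $|\mathcal M_r|\le\fr^r\mathrm e^{C\vartheta r}\le(2\fr)^r$ for small $\vartheta$. By Cauchy's estimate, the coefficient $F_k^{(r)}/r!$ is at most $K^k(4\fr)^{-r}$ in modulus. This proves the bound.

For fixed $r$ we have $\mathcal M_r=(\alpha_o\mu_1^{\bar a})^r+O(b^2)$, and $\alpha_o\to\rho_{\bar a}$ in probability. The limit follows by dominated convergence.
\end{proof}

To a pair $(z,\mu)$ we associate
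\begin{equation}\label{eq:zetaeps}
\zeta=\sum_a\frac{n_a}N(g_a+\mu_1^a),\qquad\eps=\mu-\cT(z,\mu).
\end{equation}
We also set
\[
A=\tfrac18\sum_a\rho_a^{-1/2}=\tfrac18(1+\sqrt d),\qquad\ell(\eps)=-\tfrac12\sum_a\rho_a\eps_1^a .
\]

\begin{lemma}\label{lem:Z}
The following hold for $(z,\mu)$ in an $N$-independent neighborhood of $(E_0,0)$.
\begin{enumerate}
\item If $E_0=\sigma_+$, then $z=\cZ(\zeta,\eps)$. The function $\cZ$ is holomorphic and uniformly bounded on a fixed ball around $(-\sigma_+,0)$, and real for real arguments. There are real numbers $\sigma_N\to\sigma_+$, $\zeta_N\to-\sigma_+$, $A_N\to A$ and real functionals $\ell_N\to\ell$ such that
\begin{equation}\label{eq:Z}
\cZ(\zeta,\eps)=\sigma_N+A_N(\zeta-\zeta_N)^2+\ell_N(\eps)+O\big(|\zeta-\zeta_N|^3+\|\eps\||\zeta-\zeta_N|+\|\eps\|^2\big).
\end{equation}
\item If $E_0>\sigma_+$, then $\mu$ is a uniformly bounded holomorphic function of $(z,\eps)$ on a fixed ball around $(E_0,0)$, real for real arguments.
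\end{enumerate}
\end{lemma}

\begin{proof}
Consider first the limiting map of Lemma \ref{lem:T} with $E_0=\sigma_+$. Put $y=z-\sigma_+$ and $\nu_a=\rho_a\mu_1^a$. Then $\zeta=-\sigma_++\nu_1+\nu_2$ and, up to cubic terms,
\[
\rho_a\eps_1^a=\nu_a-\nu_{\bar a}-y+\rho_a^{-1/2}(y+\nu_{\bar a})^2 .
\]
For $k\ge2$ we have $\eps_k^a=\mu_k^a$ up to quadratic terms. So the linearization of $(z,\mu)\mapsto(\zeta,\eps)$ is invertible, and it gives $y=\ell(\eps)$. If $\eps=0$, summing over $a$ gives $y=A(\zeta+\sigma_+)^2+O(|\zeta+\sigma_+|^3)$.

Uniform convergence of holomorphic maps implies convergence of their derivatives on smaller balls. Hence the inverse function theorem applies uniformly for large $N$. Let $\zeta_N$ be the critical point of $\cZ(\cdot,0)$ near $-\sigma_+$, which is unique and hence real. Then \eqref{eq:Z} is the Taylor expansion at $(\zeta_N,0)$.

For $E_0>\sigma_+$, the limiting linearization of $\mu\mapsto\eps$ is the identity on the components $k\ge2$. On the components $k=1$ it has determinant $1-\rho_1\rho_2g_1^2g_2^2>0$. The same argument gives (2).
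\end{proof}

\begin{definition}[Random edge]\label{def:L}
Let $\eta_0=N^{-0.46}$ and $z_0=\sigma_N+\ii\eta_0$. Fix a smooth compactly supported $\psi:\mathbb C\to\mathbb R$ with $\psi(w)=\re(w^2)$ for $|w|\le2/\sqrt A$. Set
\[
L=\sigma_N-A_N\eta_0\,\psi\Big(\frac{m(z_0)-\zeta_N}{\sqrt{\eta_0}}\Big),\qquad\mathcal L=L^2,\qquad L_+=\sigma_N^2 .
\]
\end{definition}

We will see that $L=\sigma_N-A_N\re\big[(m(z_0)-\zeta_N)^2\big]$ with probability tending to one. The truncation by $\psi$ ensures that
\begin{equation}\label{eq:Lo}
|L-L^{(o)}|\lesssim\sqrt{\eta_0}\,|m(z_0)-m^{(o)}(z_0)|\le N^{-0.77},
\end{equation}
and that $L=L^{(o)}$ unless $|m(z_0)-\zeta_N|\lesssim\sqrt{\eta_0}$.

\section{Proof of local laws}\label{sec:local}

\subsection{The entrywise law}
Let $\Omega$ be the event that $\alpha_x\le\alpha_a^*-\delta$ for all $a$ and all $x\in V_a$. We need a smooth version of its indicator. Let $\varphi_a$ be nonincreasing and Lipschitz, equal to $1$ below $\alpha_a^*-2\delta$ and to $0$ above $\alpha_a^*-\delta$. Put
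\[
\chi=\prod_a\prod_{x\in V_a}\varphi_a(\alpha_x).
\]
Then $\Omega\subset\Omega^{(o)}$, $\chi\le\chi^{(o)}$ and $\chi\le\mathbf 1_\Omega$. Call $x\in V_a$ \emph{critical} if $\alpha_x>\alpha_a^*-3\delta$, and let $p_N=\max_x\PP(x\text{ is critical})$.

\begin{lemma}\label{lem:cut}
We have $p_N=o(N^{-1}q^{-2})$ and $\E(\chi^{(o)}-\chi)\lesssim p_N$. Outside a negligible event,
\[
\E_o(\chi^{(o)}-\chi)\lesssim N^{-1},\qquad\sum_o(\chi^{(o)}-\chi)\lesssim1 .
\]
\end{lemma}

\begin{proof}
The $\alpha_x$ with $x\in V_a$ are i.i.d., so $\PP(\alpha_x>\alpha_a^*-4\delta)=o(1/N)$. We use the size-bias inequality (cf.\ \cite{AB})
\[
t\,\PP(\alpha_o\ge t)\le\sum_u\E\big[h_u^2\,\mathbf 1(\alpha_o-h_u^2\ge t-b^2)\big]\le\E\alpha_o\cdot\PP(\alpha_o\ge t-b^2).
\]
Since $\alpha_a^*-4\delta>\rho_{\bar a}+\delta$, iterating it $c\log N$ times gives $p_N\le N^{-1-c}$. This proves the first claim if $q\le N^{c/3}$. For larger $q$, being critical is a negligible event by \eqref{eq:Freed}.

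By independence within each type, there are at most $C$ critical vertices outside a negligible event. Also $\max_x\alpha_x\le C$ by \eqref{eq:Cher}. The remaining claims now follow from
\[
\chi^{(o)}-\chi\lesssim\mathbf 1(o\text{ is critical})+\sum_uh_u^2\,\mathbf 1(u\text{ is critical in }H^{(o)}).\qedhere
\]
\end{proof}

For a small constant $c_1>0$, let $\mathcal S=\{\sigma_+-c_1\le E\le C_1,\ N^{-3/4}\le\eta\le C_1\}$. The next estimate has the degree-dependent form used in \cite{ADK2}. Its proof follows the usual bootstrap scheme, as in \cite{HKM}.

\begin{proposition}\label{prop:entry}
On $\Omega$, outside a negligible event, uniformly in $z\in\mathcal S$ and for $a=1,2$,
\[
\max_{x\ne y}|G_{xy}|+\max_{x\in V_a}\Big|G_{xx}+\frac1{z+\alpha_xm_{\bar a}}\Big|+\av_{x\in V_a}|G_{xx}-m_a|=o(1).
\]
For $\eta\ge1$, neither $\Omega$ nor Assumption \ref{ass}(2) is needed. The same holds for each $H^{(T)}$ on $\Omega^{(T)}$, uniformly in $|T|\le(\log N)^2$. Moreover, $|R_o|\le b$ on $\Omega^{(o)}$, outside a negligible event.
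\end{proposition}

\begin{proof}
We take $T=\emptyset$; the other cases are identical. All large deviation bounds below hold simultaneously for all vertices and all $z$, by a union bound over a fine net.

Suppose that the entries of $G^{(o)}(z)$ are bounded by a constant. The Ward identity gives $\av_v|G^{(o)}_{uv}|^2\lesssim N^{-1/4}$. By \eqref{eq:Freed}, the sums $(G^{(o)}h)_y$ and $\kappa_u=\sum_{v<u}h_vG^{(o)}_{uv}$ are then at most $\sqrt b$ in modulus. By \eqref{eq:Ros} and Markov's inequality, $\av_u|\kappa_u|^2\le N^{-1/8}$. Applying \eqref{eq:Freed} to the martingale $R_o=2\sum_uh_u\kappa_u$ gives $|R_o|\le b$.

Now suppose that the entries of $G$ and of all $G^{(o)}$ are bounded by a constant at $z$ and on the vertical segment above it. By \eqref{eq:Schur} and \eqref{eq:res}, we get $G_{xy}=o(1)$ for $x\ne y$, and $G_{uu}-G_{uu}^{(o)}=o(1)$ for $u\ne o$. Hence
\[
-1/G_{xx}=z+\sum_uH_{xu}^2G_{uu}+o(1).
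\]
The matrix $(H_{xy}^2-\E H_{xy}^2)$ has norm $O(\sqrt b)$ by \eqref{eq:BvH}. With $f_a=N^{-1}\sum_{x\in V_a}G_{xx}$, it follows that
\begin{equation}\label{eq:avsce}
\av_{x\in V_a}|1+G_{xx}(z+f_{\bar a})|^2=o(1).
\end{equation}
Thus $\rho_a+f_a(z+f_{\bar a})=o(1)$, and eliminating $f_2$ gives
\[
f_1^2+\big(z+(\rho_1-\rho_2)/z\big)f_1+\rho_1=o(1).
\]
The two roots of this quadratic are at distance $\asymp|z-\sigma_+|^{1/2}$, and $|z-\sigma_+|$ increases with $\eta$. At $\eta=C_1$, the value $f_1$ is close to the small root $\rho_1m_1$. By continuity in $\eta$ we get $f_a=\rho_am_a+o(1)$ on the whole segment. Then \eqref{eq:avsce} gives $\av_x|G_{xx}-m_a|=o(1)$.

Since $b^{-2}\asymp\log N$, the bound \eqref{eq:Cher} now shows that $\sum_uh_u^2|G^{(o)}_{uu}-m_{\bar a}|=o(1)$ for every $o$. Hence $-1/G_{oo}=z+\alpha_om_{\bar a}+o(1)$.

The boundedness hypothesis is automatic for $\eta\ge1$. On $\Omega$ we have $|z+\alpha_om_{\bar a}|\asymp1$ throughout $\mathcal S$, if $c_1$ is small. So, by \eqref{eq:res}, the conclusion at $z$ implies the hypothesis at $z-\ii N^{-10}$ with a fixed constant. Induction completes the proof.
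\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:out}]
Let $\alpha\in[\alpha_a^*+\delta/2,C]$. The function $E+\alpha m_{\bar a}(E)$ is increasing on $[\sigma_+,\infty)$ and negative at $\sigma_+$. Hence the probability measure with Stieltjes transform $-1/(z+\alpha m_{\bar a})$ has an atom of mass at least $2c$ above $\sigma_++2c$, uniformly in $\alpha$.

Apply Proposition \ref{prop:entry} with $\eta\ge1$, and the continuity theorem for Stieltjes transforms. The spectral measure of $H$ at each vertex of excess at least $d^{-1/2}+\delta$ then gives mass at least $c$ to $(\sigma_++c,\infty)$. Summing over these vertices proves the claim.
\end{proof}

\subsection{Moment bounds}
Let $\mathcal D=\{|E-E_0|\le c_0,\ N^{-0.7}\le\eta\le c_0\}$, where the constant $c_0$ is small and is chosen last. For $z\in\mathcal D$ and $x\in V_a$, put
\[
v_x=G_{xx}-g_a,\qquad\mu_k^a(z)=\av_{x\in V_a}v_x^k,\qquad\eps(z)=\mu(z)-\cT(z,\mu(z)).
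\]
On $\Omega$, Proposition \ref{prop:entry} shows that $|G_{xx}|\asymp1$, that $|v_x|\le K$, and that $\av_x|v_x|$ is as small as we wish. So Lemmas \ref{lem:T} and \ref{lem:Z} apply, with $\zeta=m(z)$. On the negligible event where the proposition fails, we set $v_x=0$.

An estimate that involves the $k$-th power of $v_x$ carries a factor $Ck^2K^k$. We do not display this factor, since it is summable against $(2K)^{-k}$.

Our control parameters are
\[
\Theta=\im m+\eta+\frac1{N\eta},\qquad\Psi=\sqrt{\frac\Theta{N\eta}} .
\]
They satisfy $N^{-1/2}+(N\eta)^{-1}\lesssim\Psi\le\Theta$, and $\Theta\lesssim1$ on each $\Omega^{(T)}$. To localize near the random edge, let $W$ denote either of the weights
\[
W=1\qquad\text{or}\qquad W=(1+|E-L|/\eta)^{-1.02}.
\]
By \eqref{eq:Lo} and the bound on $m-m^{(o)}$, deleting a vertex changes $W$ and $\Theta$ by at most a constant factor. So does moving $z$ by at most $\eta/2$.

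For a positive random variable $\Pi$, we write
\[
Y=O_p(\Pi)\qquad\text{if}\qquad\E\big[W|Y/\Pi|^p\big]\lesssim\E W\quad\text{for both weights}.
\]
``On $\Omega$'' means that $Y$ is multiplied by $\mathbf 1_\Omega$. These bounds obey H\"older's inequality. For the parameters $\Pi$ used below, they are also preserved by $\E_o$.

Throughout this section, $z'$ denotes either $\bar z$ or a point of $\mathcal D$ with $|z'-z|\le\eta/2$, and $\Delta f=f(z)-f(z')$. The spectral theorem gives $|\Delta G_{xx}|\lesssim\im G_{xx}$.

\begin{lemma}\label{lem:mom}
Fix $p>2$ and $\tau>0$. For $x\ne y$, on $\Omega$,
\begin{equation}\label{eq:mom}
\im G_{xx}=O_p(\Theta),\qquad G_{xy}=O_p(\Psi+N^{-1/p}),\qquad\Delta G_{xy}=O_p(\Psi+N^{\tau-1/p}\Theta).
\end{equation}
The same holds for minors with $|T|$ bounded. Moreover, $\E_o|R_o|^2\lesssim\Psi^2$, and $\E_o|R_o|^3=O_1(\Psi^3+N^{-1})$ on $\Omega^{(o)}$.
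\end{lemma}

\begin{proof}
On $\Omega$, the identities \eqref{eq:Schur} and \eqref{eq:res} give
\begin{gather*}
\im G_{oo}\lesssim\eta+\langle h,\im G^{(o)}h\rangle,\qquad|G_{oy}|\lesssim|(G^{(o)}h)_y|,\\
|\Delta G_{oy}|\lesssim|(\Delta G^{(o)}h)_y|+|G_{oy}|\im G_{oo}.
\end{gather*}
Let $U$ be either $G^{(o)}$ or $\Delta G^{(o)}$. By \eqref{eq:Ros} and the Ward identity,
\begin{align}
\E_o\langle h,\im G^{(o)}h\rangle^p&\lesssim\Theta^p+b^{2p-2}\av_u(\im G_{uu}^{(o)})^p,\label{eq:ros1}\\
\E_o|(Uh)_y|^p&\lesssim\Big(\frac{\im G^{(o)}_{yy}}{N\eta}\Big)^{p/2}+b^{p-2}\av_u|U_{uy}|^p.\label{eq:ros2}
\end{align}
We prove the three bounds of \eqref{eq:mom} in turn, for all minors with $|T|=O(\log N)$. For the bound under consideration, let $a_T$ be the weighted $p$-th moment for $H^{(T)}$ on $\Omega^{(T)}$, maximized over the indices. Using $\Omega^{(T)}\subset\Omega^{(T\cup o)}$, we obtain
\[
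a_T\le C\,\E W^{(T)}+Cb^{p-2}\max_oa_{T\cup o}.
\]
Here the first term of \eqref{eq:ros2} is controlled by the first bound of \eqref{eq:mom}. The summand $u=y$ contributes $N^{-1}$ in the second bound and $N^{-1}\Theta^p$ in the third. The term $|G_{oy}|\im G_{oo}$ is controlled by the first two bounds and H\"older's inequality, which costs the factor $N^\tau$.

We iterate the recursion $\lfloor\log N\rfloor$ times. Each step changes $\E W^{(T)}$ by a bounded factor, and $b\to0$. So the resulting series converges, and the remainder is smaller than any power of $1/N$. This proves \eqref{eq:mom}.

The bound on $\E_o|R_o|^2$ follows from the Ward identity. Decoupling \cite[Theorem 6.1.1]{Ver} and two applications of \eqref{eq:Ros} give
\[
\E_o|R_o|^3\lesssim\av_u\Big(\frac{\im G^{(o)}_{uu}}{N\eta}\Big)^{3/2}+\av_{u\ne v}|G^{(o)}_{uv}|^3,
\]
and we conclude by \eqref{eq:mom}.
\end{proof}

The proof of the first bound in \eqref{eq:mom} uses no relation between $W$ and the spectral parameter. So that bound also holds at $z_0$, with the weight $W$ of any $z$. From \eqref{eq:trace} and \eqref{eq:Lo} we get, on $\Omega$ and for every $p$,
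\begin{equation}\label{eq:smooth}
m-m^{(o)}=O_p\Big(\frac\Theta{N\eta}\Big),\qquad|L-L^{(o)}|\lesssim\frac{\im G_{oo}(z_0)}{N\Theta(z_0)}=O_p(N^{-1}).
\end{equation}

We next turn to fluctuation averaging. Let $Y_o$, $o\in V_a$, be random variables with values in a Hilbert space. For $o\ne o'$ we have $\E[Q_oY_o\cdot\overline{Q_{o'}Y_{o'}}]=\E[Q_oQ_{o'}Y_o\cdot\overline{Q_oQ_{o'}Y_{o'}}]$. Hence
\begin{equation}\label{eq:var}
\E\Big|\av_oQ_oY_o\Big|^2\le n_a^{-1}\max_o\E|Q_oY_o|^2+\max_{o\ne o'}\E|Q_{o'}Y_o|^2 .
\end{equation}

\begin{lemma}\label{lem:FA}
Let $\Pi$ be a deterministic multiple of $\Theta$, and let $\Pi_1\in\{\Psi,\Theta\}$ satisfy $\Pi_1(N^{-1/2}+(N\eta)^{-1})\lesssim\Pi$. Suppose that $Y_o$ vanishes off $\Omega$ and that $Y_o=O_4(\Pi_1)$. Suppose also that $Y_o-Y_o^{(o')}=O_2(\Pi)$ for $o\ne o'$, with some $H^{(o')}$-measurable $Y_o^{(o')}$. Then $\av_oQ_oY_o=O_2(\Pi)$ on $\Omega$.
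\end{lemma}

\begin{proof}
Put $w=W^{1/2}/\Pi$. By \eqref{eq:smooth}, $(w-w^{(o)})/w=O_4((N\eta)^{-1})$ on $\Omega$. Write
\[
wQ_oY_o=Q_o(wY_o)+(w-w^{(o)})Q_oY_o-Q_o\big((w-w^{(o)})Y_o\big).
\]
On $\Omega$, the last two terms have second moment $O(\E W)$ by H\"older's inequality. To the first term apply \eqref{eq:var}, using
\[
Q_{o'}(wY_o)=Q_{o'}\big[(w-w^{(o')})Y_o+w^{(o')}(Y_o-Y_o^{(o')})\big].\qedhere
\]
\end{proof}

\subsection{The error in the self-consistent equation}
Fix a smooth function on $\mathbb C$ that vanishes for $|t|\le2\fr$ and equals $1$ for $|t|\ge3\fr$. From now on, if $F$ is bounded and holomorphic on $\{|t|>\fr\}$, then $F$, $F'$ and $F''$ are understood to be multiplied by this cutoff. They are then smooth on $\mathbb C$, with bounded derivatives. On $\Omega$ we still have $v_o^k=F_k(t_o+R_o)$.

\begin{lemma}\label{lem:row}
Let $o\in V_a$. On $\Omega^{(o)}$ we have $\PP_o(|t_o|<4\fr)\lesssim N^{-1}$ and
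\begin{equation}\label{eq:row0}
\E_oF_k(t_o)=\cT_k^a(z,\mu^{(o)})+O(N^{-1}).
\end{equation}
If $F$ is as above, or is a derivative of such a function, then for $u\ne v$,
\begin{equation}\label{eq:row1}
\E_o[F(t_o)h_u]=\frac{f(G^{(o)}_{uu})}N+O(N^{-2}),\qquad\E_o[F(t_o)h_uh_v]=\frac{\tilde f(G^{(o)}_{uu},G^{(o)}_{vv})}{N^2}+O(N^{-3}).
\end{equation}
The functions $f,\tilde f$ depend only on $F$ and $H^{(o)}$. They are holomorphic and $O(b)$ when their arguments lie within distance $2K$ of $g_{\bar a}$.
\end{lemma}

\begin{proof}
Write $t_o=z+\alpha_og_{\bar a}+\Sigma$, with $\Sigma=\sum_uh_u^2v_u^{(o)}$. If $\alpha_o\le\alpha_a^*-\delta$ and $|\Sigma|\le\fr$, then $|t_o|\ge4\fr$, and the Taylor polynomial in \eqref{eq:T} equals $F_k(t_o)+O(N^{-1})$. The first condition fails with probability at most $p_N$. When it holds, the Taylor polynomial is at most $N^C$, with $C$ independent of $c_0$. By \eqref{eq:Cher},
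\[
\PP_o(|\Sigma|>\fr)\le\Big(C\av_u|v_u^{(o)}|\Big)^{c\log N}\le N^{-C-1}
\]
for small $c_0$. This proves the first two claims.

Let $t'=t_o-h_u^2G^{(o)}_{uu}$, which is independent of $h_u$. Since $\E h_u=0$,
\[
\E_o[F(t_o)h_u]=\E_o\big[\tilde h\,\big(F(t'+\tilde h^2G^{(o)}_{uu})-F(t')\big)\big],
\]
where $\tilde h$ is an independent copy of $h_u$, also averaged over. Replacing $t'$ by $t_o$ and restricting to $|t_o|\ge4\fr$ each cost $O(N^{-1}\E|\tilde h|^3)$. So we may take
\[
f(g)=N\E_o\big[\mathbf 1(|t_o|\ge4\fr)\,\tilde h\,\big(F(t_o+\tilde h^2g)-F(t_o)\big)\big].
\]
This function is holomorphic, and $|f|\lesssim N\E|\tilde h|^3\le b$. The second formula is obtained in the same way, with a second difference of $F$.
\end{proof}

The terms in \eqref{eq:row1} come from odd moments of the entries. To control them, define
\[
J_k^a(y)=\frac1N\sum_{x\in V_a}v_x^kG_{xy},\qquad\cJ(y)=\sum_a\sum_{k\ge0}(2K)^{-k}|J_k^a(y)| .
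\]
Expanding $f$ in a power series around $g_{\bar a}$ gives
\begin{equation}\label{eq:fJ}
\Big|\av_uf(G^{(o)}_{uu})G^{(o)}_{uy}\Big|\lesssim b\,\cJ^{(o)}(y),
\end{equation}
and likewise for $\tilde f$ with its second argument fixed.

\begin{lemma}\label{lem:J}
We have $\chi\|\cJ\|_N=O_2(\Psi^2)$, and the same holds for $H^{(o)}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:FA} to the vectors $Y_o=\chi v_o^kG_{o\,\cdot}$, with the norm $\|\cdot\|_N$. By the Ward identity, $\|G_{o\,\cdot}\|_N=O_p(\Psi)$ on $\Omega$. Let $Y_o^{(o')}$ be the same vector for $H^{(o')}$. By \eqref{eq:res},
\[
\|Y_o-Y_o^{(o')}\|_N\lesssim\chi|G_{oo'}|\big(\|G_{o\,\cdot}\|_N+\|G_{o'\cdot}\|_N\big)+(\chi^{(o')}-\chi)\|G^{(o')}_{o\,\cdot}\|_N .
\]
In the second moment, exchangeability lets us average $|G_{oo'}|^2$ over the index that is absent from the other factor. The Ward identity then shows that the first term is $O_2(\Psi^2)$. The second is $O_2(N^{-1/2}\Psi)$ by Lemma \ref{lem:cut}. Hence $\av_oQ_oY_o=O_2(\Psi^2)$ on $\Omega$.

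It remains to estimate $\av_o\E_oY_o$. The entries $y=o$ contribute $O(1/N)$ to this average. For $y\ne o$,
\[
Y_o(y)=\chi F(t_o+R_o)(G^{(o)}h)_y,\qquad F(t)=F_k(t)/t .
\]
Note that $\E_o\|G^{(o)}h\|_N^2\lesssim\Psi^2$. So, by Cauchy--Schwarz, replacing $\chi$ by $\chi^{(o)}$ and dropping $R_o$ changes $\E_oY_o$ by $O(\Psi^2)$ in norm. By \eqref{eq:row1} and \eqref{eq:fJ}, what is left has norm $O(b\chi^{(o)}\|\cJ^{(o)}\|_N+N^{-1})$.

On $\Omega$, \eqref{eq:res} gives $\|\cJ^{(o)}-\cJ\|_N\lesssim\|G_{o\,\cdot}\|_N^2=O_2(\Psi^2)$, and Lemma \ref{lem:cut} gives $\av_o\chi^{(o)}=\chi+O(1/N)$. Summing over $a$ and $k$, we get
\[
\chi\|\cJ\|_N\le Cb\,\chi\|\cJ\|_N+O_2(\Psi^2).
\]
Since $b\to0$, the claim follows. The proof for $H^{(o)}$ is the same.
\end{proof}

We now expand $F_k(t_o+R_o)$ to second order in $R_o$. By Lemmas \ref{lem:cut} and \ref{lem:row} and by \eqref{eq:fJ},
\begin{equation}\label{eq:Eo}
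\E_o[\chi v_o^k]=\chi^{(o)}\Big(\cT_k^a(z,\mu^{(o)})+\tfrac12\E_o[F_k''(t_o)R_o^2]+O\big(b\|\cJ^{(o)}\|_N+\E_o|R_o|^3\big)\Big)+O(N^{-1}).
\end{equation}
Here $\cT^a$ depends only on the moments of type $\bar a$. On $\Omega$, deleting $o$ changes these moments by $O(\|G_{o\,\cdot}\|_N^2)$ in norm. Using Lemma \ref{lem:J}, $|R_o|\le b$ and $\av_o\chi^{(o)}=\chi+O(1/N)$, we conclude that on $\Omega$,
\begin{equation}\label{eq:epsQ}
\chi\eps_k^a=\av_{o\in V_a}Q_o(\chi v_o^k)+O_2(\Psi^2).
\end{equation}

\begin{proposition}\label{prop:eps}
Let $\upsilon=(N\eta)^{-1}+N^{-0.49}$. Then
\begin{equation}\label{eq:incr}
\chi\|\eps(z)-\eps(z')\|=O_2(\Theta\upsilon).
\end{equation}
For $E_0=\sigma_+$ we also have $\E\chi^2\|\eps(z_0)\|^2\lesssim N^{-1}$.
\end{proposition}

\begin{proof}
By \eqref{eq:epsQ}, it suffices for \eqref{eq:incr} to apply Lemma \ref{lem:FA} to $Y_o=\chi\Delta(v_o^k)$, which is $O_4(\Theta)$. Let $Y_o^{(o')}$ be the same variable for $H^{(o')}$. The change of $\chi$ contributes $O_2(N^{-1/2}\Theta)$ to $Y_o-Y_o^{(o')}$. By \eqref{eq:res}, the rest is bounded on $\Omega$ by a constant times
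\[
\big(|G_{oo'}(z)|+|G_{oo'}(z')|\big)|\Delta G_{oo'}|+|G_{oo'}(z)|^2\big(\im G_{oo}+\im G_{o'o'}+\im G_{oo}^{(o')}\big).
\]
The second term is $O_2((\Psi^2+N^{-0.49})\Theta)$, by \eqref{eq:mom} with $p=2/0.49$ and H\"older's inequality.

For the first term, let $\tau=1/200$ and $\theta\in\{\tau,2\tau,\dots,99\tau\}$. H\"older's inequality with exponents $1/(\frac12-\theta)$ and $1/\theta$ shows that this term is $O_2(\Pi_\theta)$, where
\[
\Pi_\theta=(\Psi+N^{\theta-1/2})(\Psi+N^{\tau-\theta}\Theta).
\]
There are finitely many $\theta$, so it is also $O_2(\min_\theta\Pi_\theta)$. Take the smallest $\theta$ with $N^{\tau-\theta}\Theta\le\Psi$. Then $N^\theta\Psi\le N^{2\tau}\Theta$, and so $\Pi_\theta\lesssim\Psi^2+N^{-0.49}\Theta=\Theta\upsilon$. If there is no such $\theta$, take $\theta=99\tau$, which gives $\Pi_\theta\lesssim N^{-0.49}\Theta$. This proves \eqref{eq:incr}.

At $z_0$ we use $W=1$, and note that $\Psi^4\lesssim(N\eta_0)^{-2}\le N^{-1}$ on $\Omega$. By Lemma \ref{lem:cut} and \eqref{eq:mom},
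\[
\E|Q_{o'}(\chi v_o^k)|^2\lesssim p_N+\E\mathbf 1_\Omega|G_{oo'}|^4\lesssim N^{-1}.
\]
Now apply \eqref{eq:var} and \eqref{eq:epsQ}.
\end{proof}

\subsection{Location of the largest eigenvalue}
Let $\Xi$ be the event on which $\chi=1$, $\|H\|\le C_1-2$, the conclusion of Proposition \ref{prop:entry} holds, and $\|\eps(z_0)\|\le N^{-0.49}$ for the base point $\sigma_+$. Then $\PP(\Xi)\to1$. On $\Xi$, the function $\eps$ is holomorphic in $\mathcal D$. Put
\[
\omega(z)=(1+|E-L|/\eta)^{0.51}(N\eta^{3/2})^{0.01},\qquad\mathcal E(z)=\eta\|\partial_z\eps(z)\|+\|\im\eps(z)\| .
\]
By Cauchy's formula and \eqref{eq:incr}, with the nonconstant weight $W$,
\[
\E\big[\mathbf 1_\Xi\,\mathcal E^2/(\Theta\upsilon\omega)^2\big]\lesssim(N\eta^{3/2})^{-0.02}\,\E W .
\]
Since $\int W\,\mathrm dE\lesssim\eta$, the integral of the right side against $\eta^{-2}\mathrm dE\,\mathrm d\eta$ over $\eta\ge N^{-2/3}/2$ is bounded. The functions $\|\partial_z\eps\|$ and $\|\im\eps\|$ are subharmonic, and $\Theta\upsilon\omega$ varies by a bounded factor on discs of radius $\eta/4$. Hence there is a random variable $\ft\ge1$ with $\E\ft^2\lesssim1$ such that, on $\Xi$,
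\begin{equation}\label{eq:unif}
\mathcal E(z)\le\ft\,\Theta\upsilon\omega\qquad\text{for all }|E-E_0|\le c_0/2,\quad N^{-2/3}\le\eta\le c_0/4 .
\end{equation}

\begin{proposition}\label{prop:edge}
Let $E_0=\sigma_+$. On $\Xi$,
\begin{equation}\label{eq:Leps}
L=\sigma_N+\re\ell_N(\eps(z_0))+O(N^{-0.69}).
\end{equation}
For $z=L+\ii xN^{-2/3}$ with $1\le x\le N^{2/3}\eta_0$, we have on $\Xi$
\begin{align}
\|\eps(z)-\eps(z_0)\|&\lesssim\ft^2N^{-2/3}(x^{-0.48}+N^{-0.04}),\label{eq:vert1}\\
|A_N(m-\zeta_N)^2-(z-L)|&\lesssim\ft^2N^{-2/3}(x^{-0.48}+N^{-0.02})+|m-\zeta_N|^3.\label{eq:vert2}
\end{align}
Finally,
\begin{equation}\label{eq:noout}
\lim_{x\to\infty}\limsup_{N\to\infty}\PP\big(\sqrt{\lambda_1}>L+xN^{-2/3}\big)=0 .
\end{equation}
\end{proposition}

\begin{proof}
We work on $\Xi$, and write $\mathring m=m-\zeta_N$ and $D(z)=\|\eps(z)-\eps(z_0)\|$. Recall that $|\mathring m|$ is small on $\mathcal D$.

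\emph{Step 1: the quadratic equation.}
At $z_0$, \eqref{eq:Z} first gives $A_N\mathring m^2=\ii\eta_0(1+o(1))$, and then
\[
A_N\mathring m(z_0)^2=\ii\eta_0-\ell_N(\eps(z_0))+O(N^{-0.69}).
\]
So the truncation in Definition \ref{def:L} is inactive, and \eqref{eq:Leps} follows. In particular $|L-\sigma_N|\ll\eta_0$. By \eqref{eq:unif}, both $\|\im\eps(z_0)\|$ and $D(L+\ii\eta_0)$ are $O(\ft N^{-0.71})$. Applying \eqref{eq:Z} to $z=\cZ(m,\eps(z_0))+O(D)$, we get
\begin{equation}\label{eq:quad}
|A_N\mathring m^2-(z-L)|\lesssim|\mathring m|^3+D+\ft N^{-0.69}.
\end{equation}
For $\eta\ge N^{-2/3}$ this implies
\begin{equation}\label{eq:Theta}
\Theta^2\lesssim|z-L|+D+\ft N^{-0.69}.
\end{equation}

\emph{Step 2: the line $E=L$.}
Let $D_*$ be the supremum of $N^{2/3}D(L+\ii x'N^{-2/3})$ over $x\le x'\le N^{2/3}\eta_0$. Note that $N^{2/3}\eta_0\le N^{0.21}$. Integrating \eqref{eq:unif} and using \eqref{eq:Theta}, we find
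\begin{align*}
D_*&\lesssim\ft N^{-0.04}+\ft\int_x^{N^{0.21}}(x'+D_*+\ft)^{1/2}\Big(\frac1{x'}+N^{-0.15}\Big)x'^{\,0.015}\,\frac{\mathrm dx'}{x'}\\
&\lesssim\ft\,(D_*+\ft)^{1/2}(x^{-0.48}+N^{-0.04}).
\end{align*}
This proves \eqref{eq:vert1}. Then \eqref{eq:vert2} follows from \eqref{eq:quad}.

\emph{Step 3: no eigenvalues just outside the edge.}
Fix $t_0$ and suppose that $\ft\le t_0$. Let $\kappa=xN^{-2/3}\le c_0/4$, with $x$ large depending on $t_0$, and put $\eta_\kappa=x^{1/8}N^{-2/3}$. Consider the polygonal path through the points
\[
L+\ii\min(\kappa,\eta_0),\qquad L+\ii\kappa,\qquad L+\kappa+\ii\kappa,\qquad z=L+\kappa+\ii\eta_\kappa .
\]
On this path $\eta_\kappa\le\eta\le\kappa$, and
\[
\upsilon\omega\lesssim\big((N\eta)^{-1}+N^{-0.49}\big)(\kappa/\eta)^{0.51}(N\eta^{3/2})^{0.01}.
\]
The right side is a sum of negative powers of $\eta$. At $\eta_\kappa$ it is $O(\sqrt\kappa\,x^{0.01}(x^{-1/8}+N^{-0.15}))=O(\sqrt\kappa\,x^{-0.1})$. Hence the integral of $\upsilon\omega/\eta$ along the path is $O(\sqrt\kappa\,x^{-0.1})$.

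As long as $D\le\kappa$, \eqref{eq:Theta} gives $\Theta\lesssim\sqrt\kappa$. By \eqref{eq:vert1}, \eqref{eq:unif} and continuity, we get $D\lesssim t_0^2x^{-0.1}\kappa$ along the whole path. At the endpoint, \eqref{eq:quad} then gives $|\re\mathring m|\asymp|\mathring m|\asymp\sqrt\kappa$. Also $\|\eps(z)\|\lesssim N^{-0.49}+\kappa$, which is much smaller than $\sqrt\kappa$. Since $\cZ$ is real for real arguments,
\[
|\im\cZ(m,\re\eps)|\ge\big(2A_N|\re\mathring m|-C|\mathring m|^2-C\|\eps\|\big)\im m\gtrsim\sqrt\kappa\,\im m .
\]
Taking imaginary parts in $z=\cZ(m,\eps)$, we obtain
\[
\sqrt\kappa\,\im m\lesssim\eta_\kappa+\|\im\eps\|\lesssim\eta_\kappa+t_0x^{-0.1}\sqrt\kappa\,\Theta .
\]
Since $N\eta_\kappa^2/\sqrt\kappa=x^{-1/4}$, this gives $\im m<1/(N\eta_\kappa)$ for large $x$. So $L+\kappa$ is not an eigenvalue of $H$.

\emph{Step 4: no distant eigenvalues.}
Take a base point $E_0>\sigma_+$ and $\eta=N^{-0.6}$, so that $\upsilon\omega\lesssim N^{-0.09}$. By Lemma \ref{lem:Z}(2) and \eqref{eq:unif},
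\[
\im m\lesssim\eta+\ft N^{-0.09}\Theta\qquad\text{for }|E-E_0|\le c_0/2 .
\]
Hence, with probability tending to one, $\im m<1/(N\eta)$ on this interval, and it contains no eigenvalue. Finitely many such intervals cover the part of $[\sigma_+,C_1-2]$ not reached by Step 3. Letting $t_0\to\infty$ proves \eqref{eq:noout}.
\end{proof}

\section{Proof of Tracy--Widom limit for the largest eigenvalues}\label{sec:TW}

In this section $E_0=\sigma_+$, so $g_a=-\rho_a^{-1/2}$. Let
\[
\beta=(A_N/N^2)^{1/3},\qquad S_N(w)=N\beta\big(m(L+\beta w)-\zeta_N\big).
\]
This is a Nevanlinna function with a unit mass at $(\lambda-L)/\beta$ for each eigenvalue $\lambda$ of $H$.

\subsection{The loop equation}
Since $L$ is random, we evaluate $G$ at deterministic energies $E$ and integrate over them. Put
\[
s(w)=N\beta\big(m(E+\beta w)-\zeta_N\big),\qquad\fe=\frac{E-L}\beta,\qquad\bE\,Y=\E\int Y\,\frac{\mathrm dE}\beta .
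\]
Thus $s=S_N(\fe+\cdot)$. Fix $n\ge1$ and $w_1,\dots,w_n$ in the upper half-plane, and let $z_j=E+\beta w_j$. Let
\[
\Phi=\Phi\big(\fe,\hX,s(w_1),\dots,s(w_n)\big)
\]
be a smooth compactly supported function of its arguments. Write $\partial_j,\bar\partial_j$ for the complex derivatives in $s(w_j)$. With $\cK$ defined from $s$ as in \eqref{eq:K}, set
\[
\mathcal A_w\Phi=\big(s(w)^2+s'(w)-w\big)\Phi+2\sum_j\big(\cK(w,w_j)\partial_j\Phi+\cK(w,\bar w_j)\bar\partial_j\Phi\big).
\]

\begin{proposition}\label{prop:loop}
For fixed $w,w'$ with imaginary parts at least $2A^{-1/3}$, we have $\bE[\mathcal A_w\Phi-\mathcal A_{w'}\Phi]\to0$.
\end{proposition}

Let $z=E+\beta w$ and $z'=E+\beta w'$, and let $\Delta$ denote the difference of the values at $z$ and $z'$. For $o\in V_a$, define $\Phi^{(o)}$ using $L^{(o)}$, $s^{(o)}$ and $\hX^{(o)}=\hX-qM^{-1/2}(\alpha_o-\E\alpha_o)$.

Let $I_o$ be the indicator of $|\fe^{(o)}|+|s^{(o)}(w_1)|\le C$. We take $C$ so large that $I_o=1$ on the supports of $\Phi$ and $\Phi^{(o)}$. When $I_o=1$, the function $s$ is locally bounded, and $W\asymp1$ and $\Theta\asymp\Psi\asymp N^{-1/3}$ at all the points $z,z',z_j$. The measure $\bE[I_o\,\cdot\,]$ has bounded mass, and $\int W\,\mathrm dE\lesssim\beta$. So every $O_p$ bound of Section \ref{sec:local} becomes an $L^p$ bound for this measure.

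We also use the measure $\nu_o=\bE[I_o\chi^{(o)}\,\cdot\,]$. By Lemma \ref{lem:cut},
\begin{equation}\label{eq:nu}
\nu_o(\Omega^c)+\nu_o\big[(1-\chi/\chi^{(o)})^2\big]\lesssim N^{-1}.
\end{equation}
By Proposition \ref{prop:entry}, the following limits hold in measure at $z,z',z_j$ and $z_0$:
\[
\chi\to1,\qquad\mu\to0,\qquad G_{oo}\to g_a,\qquad t_o\to-1/g_a .
\]
We repeatedly use that a bounded factor tending to zero in measure, multiplied by a factor bounded in $L^p$, tends to zero in $L^{p'}$ for $p'<p$.

Call $\langle h,Uh\rangle$ a \emph{regular form} if $U$ is symmetric and $H^{(o)}$-measurable, and $|\langle f,Uf\rangle|\lesssim N^{1/3}\langle f,\im G^{(o)}(z)f\rangle$ for all real $f$. Examples are $U=N^{1/3}\Delta G^{(o)}$ and $U=N^{1/3}\beta\,G^{(o)}(z_j)^2$. By \eqref{eq:ros1} and \eqref{eq:mom}, regular forms and their diagonal coefficients are bounded in every $L^p(\nu_o)$. For any symmetric $H^{(o)}$-measurable $U,U'$,
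\begin{equation}\label{eq:cov}
\E_o\big[Q_o\langle h,Uh\rangle\cdot\langle h,U'h\rangle\big]=\frac2{N^2}\sum_{u,v\in V_{\bar a}}U_{uv}U'_{uv}+O\Big(b^2\av_u|U_{uu}U'_{uu}|\Big).
\end{equation}

\begin{lemma}\label{lem:Phi}
There is an $H^{(o)}$-measurable $c^{(o)}$, bounded in every $L^p(\nu_o)$, such that in $L^2(\nu_o)$,
\[
N^{1/3}(\Phi-\Phi^{(o)})=c^{(o)}+g_aN^{1/3}\beta\sum_j\Big(\partial_j\Phi^{(o)}\langle h,G^{(o)}(z_j)^2h\rangle+\bar\partial_j\Phi^{(o)}\langle h,G^{(o)}(\bar z_j)^2h\rangle\Big)+o(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:nu} we may work on $\Omega$. Since $\E_o(\hX-\hX^{(o)})^2\lesssim1/N$, the change of $\hX$ can be ignored. By \eqref{eq:smooth}, the other arguments of $\Phi$ change by $O(N^{-1/3})$ in every $L^p$. So a first-order Taylor expansion suffices. By \eqref{eq:trace},
\[
s(w_j)-s^{(o)}(w_j)=\beta G_{oo}(z_j)\big(1+\langle h,G^{(o)}(z_j)^2h\rangle\big),
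\]
which gives the displayed sum.

It remains to show that $N(L-L^{(o)})$ is $H^{(o)}$-measurable up to $o(1)$. By Definition \ref{def:L} and \eqref{eq:trace}, it is, up to $o(1)$, a real-linear function of $\sqrt{\eta_0}\langle h,G^{(o)}(z_0)^2h\rangle$. The coefficients are bounded and $H^{(o)}$-measurable, and they vanish unless $\Theta(z_0)\lesssim\sqrt{\eta_0}$. On that event the form is bounded in every $L^p$. By \eqref{eq:cov}, its conditional variance is
\[
O\Big(\frac1{N\eta_0^{3/2}}+\frac{b^2}{\eta_0}\av_u\big(\im G^{(o)}_{uu}(z_0)\big)^2\Big),
\]
which tends to zero in $L^1$. So we may replace the form by its conditional expectation.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:loop}]
All estimates are made on the support of $\Phi$, or for the measure $\nu_o$.

\emph{Step 1: reduction to $\eps$.}
By \eqref{eq:incr}, applied along a bounded chain of points, $\chi\|\Delta\eps\|=O(N^{-2/3})$ in $L^2$. By \eqref{eq:vert1} and \eqref{eq:unif}, $\|\eps(z)\|=o(N^{-1/3})$ in measure. Subtract the identities $z=\cZ(m,\eps)$ at $z$ and $z'$, and use $A_N/(N\beta)^2=\beta$. This gives
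\begin{equation}\label{eq:loop1}
\chi\,\Delta\big(s(w)^2-w\big)=\frac\chi{2\beta}\sum_a\rho_a\Delta\eps_1^a+o(1)
\end{equation}
in measure. Both sides are bounded in $L^2$, so \eqref{eq:loop1} also holds in $L^1$.

\emph{Step 2: the conditional expectations.}
We need two trace identities. In the singular value decomposition of $X$, a singular value $\sigma$ enters each of the four blocks of $G(z)$ with coefficient $\frac12(\sigma-z)^{-1}+O(1)$. It enters each block of $G(z)^2$ with coefficient $\frac12(\sigma-z)^{-2}+O(1)$. Since $\sum_\sigma|\sigma-z|^{-2}\lesssim N^{4/3}$, we have for all types $a,a'$,
\begin{equation}\label{eq:block}
\sum_{x\in V_a,\,y\in V_{a'}}G_{xy}^2=\frac{s'(w)+o(1)}{4\beta^2},\qquad
\sum_{x,y\in V_a}G_{xy}(z)\big(G(z_j)^2\big)_{xy}=\frac{\cK(w,w_j)+o(1)}{4\beta^3}.
\end{equation}
The same holds for $G^{(o)}$, since $s-s^{(o)}\to0$ locally uniformly in measure.

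We use \eqref{eq:Eo} with $k=1$. By Lemmas \ref{lem:mom} and \ref{lem:J}, its error terms are $o(N^{-2/3})$ in $L^1$. The variable $N^{1/3}R_o$ is bounded in $L^3(\nu_o)$, and $\frac12F_1''(t_o)\to g_a^3$. Hence, in $L^1(\nu_o)$,
\[
\tfrac12\E_o[F_1''(t_o)R_o^2]=g_a^3\,\E_oR_o^2+o(N^{-2/3})=\frac{g_a^3s'(w)}{2(N\beta)^2}+o(N^{-2/3}).
\]
By Lemma \ref{lem:T} and \eqref{eq:res}, in $L^1$ on $\Omega$,
\[
\av_{o\in V_a}\big(\cT^a_1(z,\mu^{(o)})-\cT^a_1(z,\mu)\big)=-\frac{g_a^2}N\av_{o\in V_a}\sum_{u\in V_{\bar a}}\frac{G_{ou}^2}{G_{oo}}+o(N^{-2/3})=-\frac{g_a^3s'(w)}{4(N\beta)^2}+o(N^{-2/3}),
\]
where we used $g_a^2=1/\rho_a$. We add these two contributions and use $\sum_a\rho_ag_a^3=-8A$. Then \eqref{eq:loop1} becomes
\begin{equation}\label{eq:loop2}
\bE\big[\Phi\,\Delta\big(s(w)^2+s'(w)-w\big)\big]=\frac1{2\beta}\sum_a\rho_a\av_{o\in V_a}\bE\big[\Phi\,Q_o(\chi\Delta G_{oo})\big]+o(1).
\end{equation}

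\emph{Step 3: the fluctuation.}
On the right of \eqref{eq:loop2} we may replace $\Phi$ by $\Phi-\Phi^{(o)}$, because $\E_oQ_o=0$. By \eqref{eq:Schur},
\[
\Delta G_{oo}=G_{oo}(z)G_{oo}(z')\big(z-z'+\langle h,\Delta G^{(o)}h\rangle\big).
\]
Thus $(\chi/\chi^{(o)})\Delta G_{oo}=g_a^2\langle h,\Delta G^{(o)}h\rangle+o(N^{-1/3})$ in $L^2(\nu_o)$. Combine this with Lemma \ref{lem:Phi}, \eqref{eq:cov} and \eqref{eq:block}. The term $c^{(o)}$ drops out, and the error in \eqref{eq:cov} is of lower order because $b\to0$. So the right side of \eqref{eq:loop2} equals
\[
\frac{\sum_a\rho_ag_a^3}{4N^2\beta^3}\ \bE\sum_j\Delta\big(\cK(w,w_j)\partial_j\Phi+\cK(w,\bar w_j)\bar\partial_j\Phi\big)+o(1).
\]
The prefactor is $-2A/A_N$, which tends to $-2$. This proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}
By \eqref{eq:vert2}, $S_N(\ii x)$ is tight for each large fixed $x$. By Harnack's inequality and Montel's theorem, $S_N$ is then tight for locally uniform convergence. Take any subsequence along which $(S_N,\hX,\ft)$ converges in distribution, and denote the limit by $(S,Z,\ft)$.

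The representing measures converge vaguely, so the measure of $S$ is a locally finite sum of unit masses. Moreover $\E\ft^2<\infty$, and \eqref{eq:vert2} gives, for large $x$,
\begin{equation}\label{eq:infty}
|S(\ii x)^2-\ii x|\lesssim\ft^2x^{-0.48}.
\end{equation}

Let $\Phi$ now be a smooth compactly supported function of $(Z,S(w_1),\dots,S(w_n))$, and define $\mathcal A_w$ using $S$. Apply Proposition \ref{prop:loop} to the product of $\Phi$ with a bump function of $\fe$, and pass to the limit. Letting the bump function approach a point mass at $0$ gives $\E\mathcal A_w\Phi=\E\mathcal A_{w'}\Phi$.

Take $w'=\ii x$ with $x\to\infty$. We have
\[
|S'(\ii x)|\le\frac{\im S(\ii x)}x,\qquad|\cK(\ii x,w_j)|+|\cK(\ii x,\bar w_j)|\le\frac{2\im S(w_j)}{x\im w_j}.
\]
With \eqref{eq:infty}, this shows that $\E\mathcal A_{\ii x}\Phi\to0$. By analyticity in $w$, we conclude that
\begin{equation}\label{eq:limloop}
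\E\mathcal A_w\Phi=0\qquad\text{for all $w$ with }\im w>0 .
\end{equation}

Next we derive moment bounds from \eqref{eq:limloop}, in the spirit of \cite{BMP}. Fix $w$ and write $S=S(w)$. Take
\[
\Phi=\bar S^2\phi(|S|^2),\qquad\phi(x)=(1+x)^p(1+\theta x)^{-p-5},\quad0<\theta<1 .
\]
This choice is allowed by dominated convergence. Both $S'(w)$ and the values of $\cK$ that occur are $O(|S|)$, and $|\phi'(x)|\lesssim\phi(x)/(1+x)$. So \eqref{eq:limloop} gives $\E|S|^4\phi\lesssim\E(1+|S|^3)\phi$, uniformly in $\theta$. Absorbing the cubic term and letting $\theta\to0$ shows that $S(w)$ has all moments.

We may therefore use \eqref{eq:limloop} with $\Phi=f(Z)\prod_jS(w_j)$, where $f\ge0$ is a bump function and the $w_j$ lie in either half-plane. Complex conjugation covers $\im w<0$. Thus \eqref{eq:BH} holds under the probability law proportional to $f(Z)\,\mathrm d\PP$, whenever $\E f(Z)>0$. By Theorem \ref{thm:BH}, the poles of $S$ form the $\mathrm{Airy}_1$ process under each of these laws. Hence they form the $\mathrm{Airy}_1$ process and are independent of $Z$.

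Vague convergence and \eqref{eq:noout} imply that $((\sqrt{\lambda_j}-L)/\beta)_{j\le k}$ converges to $(\mathfrak a_j)_{j\le k}$. Finally,
\[
\lambda_j-\mathcal L=(2\sigma_++o_P(1))(\sqrt{\lambda_j}-L),\qquad2\sigma_+A^{1/3}=1/\gamma .
\]
This proves part (1). \qed

\subsection{Proof of Theorem \ref{thm:main}(2)}
We work at $z=z_0$ with $W=1$, and put $\varsigma=N^{-2/3}+q^{-1}N^{-1/2}$. If $\chi=1$, then \eqref{eq:Z} gives $\Theta^2\lesssim\eta_0+\|\eps(z_0)\|$. Also $\PP(\chi<1)=o(q^{-2})$ by Lemma \ref{lem:cut}. With Proposition \ref{prop:eps}, we get for bounded $|T|$
\begin{equation}\label{eq:Psi4}
\E\mathbf 1_{\Omega^{(T)}}\Psi^4\lesssim\frac{\eta_0+q^{-2}}{(N\eta_0)^2}\le N^{-0.05}\varsigma^2 .
\end{equation}
For $o\in V_a$, let
\[
Y_o=\chi v_o^k-\mathbf 1(k=1)\,g_a^2g_{\bar a}\,\alpha_o .
\]
We show that both terms in \eqref{eq:var} are $o(\varsigma^2)$.

For the first term, write
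\[
Y_o=\big[\chi^{(o)}F_k(t_o)-\mathbf 1(k=1)g_a^2g_{\bar a}\alpha_o\big]+O\big(\chi^{(o)}|R_o|+\chi^{(o)}-\chi\big).
\]
By \eqref{eq:Psi4} and Lemma \ref{lem:cut}, the error contributes $o(\varsigma^2)$. Setting $h_u$ to zero changes the bracket by $h_u^2\Gamma_u+O(h_u^4)$, where $\Gamma_u$ is bounded and independent of $h_u$. We have $\Gamma_u\to0$ in probability, because $F_k'(t_o)\to\mathbf 1(k=1)g_a^2$ and $G^{(o)}_{uu}\to g_{\bar a}$. By the Efron--Stein inequality, the expected conditional variance of the bracket is $o(N\E h_u^4)=o(q^{-2})$. So the first term is $o(\varsigma^2)$.

For the second term, $\alpha_o$ is independent of the row $o'$, since $o$ and $o'$ have the same type. Thus
\[
\E|Q_{o'}Y_o|^2\lesssim p_N+\E\mathbf 1_\Omega|G_{oo'}|^4 .
\]
By \eqref{eq:mom}, $\im G_{yy}\le N^{0.01}\Theta$ on $\Omega$ outside a negligible event, and likewise for minors. Hence \eqref{eq:Ros} and \eqref{eq:Psi4} give, for $x\ne y$ and also for minors,
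\[
\E\mathbf 1_\Omega|G_{xy}|^4\lesssim o(\varsigma^2)+q^{-2}\,\E\mathbf 1_{\Omega^{(x)}}\av_u|G^{(x)}_{uy}|^4,
\]
where $u$ ranges over the type opposite to $x$. The last expectation is $O(1/N)$ by \eqref{eq:mom}, so the left side is $o(1/N)$. For $(x,y)=(o,o')$ the summand $u=y$ does not occur, and we can insert this improved bound on the right. This gives $\E\mathbf 1_\Omega|G_{oo'}|^4=o(\varsigma^2)$.

We have $\av_{o\in V_a}Q_o\alpha_o=M\cX/n_a$. So \eqref{eq:epsQ} and dominated convergence in $k$ show that, up to $o_P(\varsigma)$ in norm, the only nonzero components of $\eps(z_0)$ are $\eps_1^a=g_a^2g_{\bar a}\rho_2\cX/\rho_a$. Therefore
\[
\ell_N(\eps(z_0))=-\frac{\rho_2}2\sum_ag_a^2g_{\bar a}\,\cX+o_P(\varsigma)=\frac{\sigma_+}2\cX+o_P(\varsigma).
\]
Inserting this in \eqref{eq:Leps} and squaring proves part (2). \qed

\subsection{Proof of Theorem \ref{thm:graph}}
Let $\mathbf e_a$ be the unit vector that is positive and constant on $V_a$ and zero elsewhere. To remove the centering, we need the following estimate.

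\begin{lemma}\label{lem:overlap}
Under Assumption \ref{ass}, for fixed $j$, a unit eigenvector $\mathbf u_j$ of $H$ with eigenvalue $\sqrt{\lambda_j}$ satisfies $\langle\mathbf u_j,\mathbf e_a\rangle^2=o_P(N^{-2/3})$ for $a=1,2$.
\end{lemma}

\begin{proof}
Let $J=J_0^a$, evaluated at $z=E+\ii\beta$. If $|E-\sqrt{\lambda_j}|\lesssim\beta$, then
\[
\langle\mathbf u_j,\mathbf e_a\rangle^2\lesssim\beta^2\|G\mathbf e_a\|^2\lesssim N^{2/3}\|J\|_N^2 .
\]
By Theorem \ref{thm:main}(1) and the tightness of $S_N$ and $\hX$, it suffices to prove $\bE[\chi^2\Phi\|J\|_N^2]=o(N^{-4/3})$ for every test function $\Phi$ as above.

Fix $o\in V_a$. By exchangeability, we may replace $\|J\|_N^2$ by $N^{-1}\sum_yG_{oy}\overline{J(y)}$, up to a bounded deterministic factor. By \eqref{eq:res}, $J(y)=J^{(o)}(y)+(N^{-1}-\langle h,J^{(o)}\rangle)G_{oy}$. Hence
\begin{equation}\label{eq:Jsplit}
\frac1N\sum_yG_{oy}\overline{J(y)}=-G_{oo}\langle h,\mathbf f\rangle+\Big(\frac1N-\overline{\langle h,J^{(o)}\rangle}\Big)\frac{\im G_{oo}}{N\beta},\qquad\mathbf f:=\frac1NG^{(o)}\overline{J^{(o)}} .
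\end{equation}
We use $L^2$ norms for the measure $\chi^{(o)}\nu_o$. By Lemma \ref{lem:J}, the norms of $\|J^{(o)}\|_N$ and $\|\mathbf f\|_N$ are $O(N^{-2/3})$ and $O(N^{-1})$, respectively. For $H^{(o)}$-measurable $\mathbf g$ and $U$,
\begin{equation}\label{eq:odd}
\E_o\langle h,\mathbf g\rangle=0,\qquad\big|\E_o[\langle h,\mathbf g\rangle\langle h,Uh\rangle]\big|\lesssim b\,\|\mathbf g\|_N\Big(\av_u|U_{uu}|^2\Big)^{1/2}.
\end{equation}

The variable $N^{1/3}(\chi/\chi^{(o)})^2\Phi\im G_{oo}$ equals a regular form plus $o(1)$. So, by \eqref{eq:odd}, the second term of \eqref{eq:Jsplit} contributes $o(N^{-4/3})$.

For the first term, let $F(t)=-1/t$. By \eqref{eq:Schur}, \eqref{eq:nu} and Lemma \ref{lem:Phi},
\[
(\chi/\chi^{(o)})^2\Phi G_{oo}=\Phi^{(o)}F(t_o)+g_a^2\Phi^{(o)}R_o+N^{-1/3}\big(g_ac^{(o)}+\text{a regular form}+o(1)\big).
\]
The form $R_o$ has zero diagonal. So \eqref{eq:odd} shows that all terms except the first contribute $o(N^{-4/3})$ when multiplied by $\langle h,\mathbf f\rangle$. Finally, \eqref{eq:row1} and \eqref{eq:fJ} give
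\[
|\E_o[F(t_o)\langle h,\mathbf f\rangle]|\lesssim b\|\cJ^{(o)}\|_N^2+N^{-1}\|\mathbf f\|_N,
\]
which contributes $o(N^{-4/3})$ by Lemma \ref{lem:J}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graph}]
Assumption \ref{ass}(1) and $q^2\asymp Np$ are immediate in case (1). The excess of a vertex is $(1-2p)/(Np(1-p))$ times its degree minus its mean degree. By the binomial Chernoff bound, a vertex in $V_a$ has excess at least $t$ with probability at most
\[
\exp\big(-(1+o(1))Np\,\rho_{\bar a}I(t/\rho_{\bar a})\big).
\]
Since $I$ is convex with $I(0)=0$, and $\rho_{\bar a}\le1$, we have $\rho_{\bar a}I(t/\rho_{\bar a})\ge I(t)$. A union bound gives Assumption \ref{ass}(2).

The normalized biadjacency matrix is $\widehat B=X+f\mathbf e_2\mathbf e_1^\dagger$, with $f=\sqrt{Mp/(1-p)}\to\infty$. Interlacing gives $\lambda_{j+2}\le\widehat\lambda_{j+1}\le\lambda_j$. We need a sharper lower bound.

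Let $\theta$ be the largest of the overlaps $|\langle\mathbf u_i,\mathbf e_a\rangle|$ with $i\le j$ and $a=1,2$. Let $v$ be a unit vector in the span of the first $j$ right singular vectors of $X$, and put $\tilde v=v-\langle v,\mathbf e_1\rangle\mathbf e_1$. Then $\widehat B\tilde v=X\tilde v$. On the event $\|X\|\le C_1$,
\[
\|\widehat B\tilde v\|^2\ge\lambda_j-C\theta^2,\qquad|\langle\widehat B\tilde v,\widehat B\mathbf e_1\rangle|\le Cf\theta,\qquad\|\widehat B\mathbf e_1\|\ge f/2 .
\]
Hence, for real $t$,
\[
\|\widehat B(\tilde v+t\mathbf e_1)\|^2\ge\lambda_j-C\theta^2+f^2t^2/8\ge(\lambda_j-C\theta^2)\|\tilde v+t\mathbf e_1\|^2 .
\]
For small $\theta$ these vectors span a space of dimension $j+1$. The min-max principle gives $\widehat\lambda_{j+1}\ge\lambda_j-C\theta^2$. Lemma \ref{lem:overlap} completes the proof of (1).

In case (2), let $Np/\log N\to B_0<B_*$. By Stirling's formula, a row has excess at least $t$ with probability $N^{-B_0I(t)+o(1)}$. Choose $t>d^{-1/2}$ with $B_0I(t)<1$. Since the rows are independent, the number of such rows tends to infinity in probability. By Proposition \ref{prop:out}, $\widehat\lambda_2\ge\lambda_3\ge\lambda_++c'$ with probability tending to one.
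\end{proof}

\end{document}
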